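# Local repulsion of Gaussian zeros and critical points: a classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when the zeros of a smooth non-degenerate Gaussian map $\mathbb R^d\to\mathbb R^d$, and in particular Gaussian critical points, can repel each other. The field is not assumed stationary, isotropic or analytic. Around each point of a dense open set, the second factorial moment of the number of zeros in a ball of radius $\rho$ has order $\rho^{d+2}$ or $\rho^{d+4}$, and the second case requires $d$ to be even. Consequently, stationary locally repulsive zero sets exist exactly in dimensions $1$, $2$ and $4$. For $d\ge2$, a centred field whose zeros are stationary and strongly repulsive must be the planar Gaussian entire function, up to a linear change of variable and a deterministic matrix factor.

**Key words:** Gaussian random fields; critical points; Kac–Rice formula; repulsive point processes; Gaussian entire function.

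**AMS Classification:** 60G60, 60G15, 60G55, 30G20.

## 1. Introduction

Ladgham and Lachièze-Rey [LL22] proposed Gaussian critical points as a possible substitute for determinantal processes in tasks that need repulsive samples. They measure the repulsion of a stationary point process by
$$\mathsf R=\lim_{\rho\to0}\frac{\mathbb E[\mathcal N_\rho(\mathcal N_\rho-1)]}{\mathbb E[\mathcal N_\rho]^2},$$
where $\mathcal N_\rho$ counts the points in a ball of radius $\rho$. The process is *locally repulsive* if $\mathsf R<1$ and *strongly repulsive* if $\mathsf R=0$. Determinantal processes with a continuous kernel have $\mathsf R=0$. For the critical points of stationary isotropic planar fields, $\mathsf R$ is bounded away from $0$ [LL22].

This leaves open whether some other Gaussian field does better. The question cannot be restricted to stationary fields, because a non-stationary field may have stationary zeros. The standard example is the *Gaussian entire function* (GEF)
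$$\mathsf f(z)=\sum_{n\ge0}\zeta_n\frac{z^n}{\sqrt{n!}},\qquad \zeta_n\ \text{i.i.d. standard complex Gaussian}.$$
Its zeros are stationary and strongly repulsive. They are also the critical points of the real Gaussian field $\operatorname{Re}\int_0^z\mathsf f$.

We answer the question for all smooth Gaussian fields satisfying a local non-degeneracy condition. Local repulsion is possible only in dimensions $1,2,4$. In every other dimension $\mathsf R=\infty$. Among centred fields in dimension $d\ge2$, the GEF is essentially the only source of stationary strong repulsion. Sodin [Sod00] proved that the GEF is unique among circularly symmetric Gaussian *analytic* functions with stationary zeros. Here the dimension, the complex structure, analyticity and circular symmetry are all deduced from repulsion and stationarity.

The proof has two parts. First, we show that a typical collision of two zeros defines a commutative real division algebra. By a theorem of Hopf it has dimension $1$ or $2$, which leaves two possible exponents. Second, strong repulsion in the plane forces an equation $\bar\partial F=b\bar F$. We recover $|b|$ and information on its phase from the three-point function, and show that stationarity of the zeros forces $b=0$.

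Sections 2 and 3 contain the assumptions and the Kac–Rice formula. Section 4 studies the Jacobian at one zero. The main results are stated in Section 5 and proved in Section 6.

## 2. Assumptions and tools

Let $F:\mathbb R^d\to\mathbb R^d$ be a Gaussian field with a.s. $\mathcal C^\infty$ paths. It need not be centred unless we say so. Its $\mathcal C^k$ norms on compact sets have all moments, by Fernique's theorem. Critical points correspond to $F=\nabla\psi$.

**Assumption 2.1.** For every smooth curve $\gamma$ with $\gamma'(0)\neq0$, the Gaussian vector $\big((F\circ\gamma)^{(j)}(0)\big)_{0\le j\le3}\in\mathbb R^{4d}$ is non-degenerate.

The assumption is in force throughout. Theorem 5.1 uses only $j\le2$. It is preserved by changes of variable and by *gauge changes* $F\mapsto GF$, where $G:\mathbb R^d\to GL_d(\mathbb R)$ is smooth and deterministic. Gauge changes do not move the zeros.

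**Example 1.** The assumption holds if all derivatives of $F$ of order at most $3$ at a point are jointly non-degenerate, but it is much weaker. It holds for the GEF and for $n$ independent GEFs on $\mathbb C^n$. For $d\ge2$ it also holds for $\nabla\psi$ whenever $\psi$ is smooth, stationary, isotropic and non-constant. Indeed, the spectrum of $\psi$ contains a sphere, so the possible jets of $\psi$ include those of all formal solutions of a Helmholtz equation. Their Cauchy data on a hypersurface containing $\gamma$ are arbitrary.

Some assumption is needed. The field $(\xi_i\cos x_i+\xi_i'\sin x_i)_{i\le d}$, with i.i.d. standard coefficients, vanishes on a randomly shifted lattice.

### 2.1. Gaussian regression

Let $\mathcal E$ be the support of the law of $F$. It is a closed affine subspace of $\mathcal C^\infty$, and we denote its direction by $\mathcal E_0$. A vector $Y$ of continuous linear functionals of $F$ is non-degenerate iff $Y$ is onto when restricted to $\mathcal E_0$. In that case
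$$F=F^Y+RY,\qquad R=\operatorname{Cov}(F,Y)\operatorname{Cov}(Y)^{-1}.\tag{1}$$
The field $F^Y$ is independent of $Y$ and has the law of $F$ given $Y=0$. Its support is $\mathcal E\cap\{Y=0\}$.

For any non-zero Gaussian vector $X$ in $\mathbb R^2$, with $\|X\|_2^2=\mathbb E|X|^2$, we have with a universal constant
$$\mathbb P(|X|\le\varepsilon\|X\|_2)\le C\varepsilon,\qquad \mathbb E\log^2(|X|/\|X\|_2)\le C.\tag{2}$$

### 2.2. Generalised analytic functions

Write $D(z,r)$ for a disc in $\mathbb C$, and $D_r=D(0,r)$. We use the Bers–Vekua similarity principle [Vek62, Chapter III].

**Proposition 1.** *Let $g\not\equiv0$ be a smooth solution of $\bar\partial g=b\bar g$ on $D_r$, with $|b|\le m$. Let $s$ be the Cauchy transform of $\mathbf 1_{D_r}b\bar g/g$, so that $\bar\partial s=b\bar g/g$. Then $g=\Phi e^s$ with $\Phi$ holomorphic, and $\|s\|_{\mathcal C^{1/2}(D_r)}\le C(m,r)$.*

Thus $|g|^2$ satisfies the sub-mean value inequality up to a constant. The zeros of $g$ are isolated and their multiplicities are their local degrees. Hence their counting measure $\mathcal N_g$ depends continuously on the non-zero solution $g$, for locally uniform convergence. Moreover
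$$\Delta\log|g|=2\pi\mathcal N_g+4\operatorname{Re}\partial(b\bar g/g).\tag{3}$$

## 3. The Kac–Rice formula

Almost surely, $dF$ is invertible at every zero [AW09, Proposition 6.5]. We use the following form of [AW09, Theorems 6.2–6.4], in which $\phi_Y$ denotes the density of $Y$.

**Theorem 3.1.** *Let $\varphi$ be a bounded Borel functional of $F$. On the open set of $k$-tuples where $Y=(F(x_1),\dots,F(x_k))$ is non-degenerate, the measure $\mathbb E[\varphi(F)\sum\delta_{(x_1,\dots,x_k)}]$, the sum running over tuples of distinct zeros, has density*
$$\phi_Y(0)\,\mathbb E\Big[\varphi(F)\prod_{i=1}^k|\det dF(x_i)|\ \Big|\ Y=0\Big].$$

The reference treats continuous weights, and Borel weights follow by a monotone class argument. For $\varphi=1$ the density is continuous and is denoted by $\mathrm K_k$.

## 4. First order

The possible Jacobians at a zero located at $x$ form the affine space
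$$W_x=\{dg(x):g\in\mathcal E,\ g(x)=0\}.$$
By Assumption 2.1, $M\mapsto Mv$ maps $W_x$ onto $\mathbb R^d$ for every $v\ne0$. In particular $W_x$ contains singular matrices, and we set
$$\beta(x)=\min\{\dim\ker M:\ M\in W_x,\ \det M=0\}.$$

We will repeatedly *correct* a function as follows. Given $(x,v)$, fix a $2d$-dimensional subspace of $\mathcal E_0$ on which $g\mapsto(g(x),dg(x)v)$ is bijective. The same holds for $(x',v')$ near $(x,v)$. So if $g\in\mathcal E$ and $(g(x'),dg(x')v')=O(\varepsilon)$, we can make this vector vanish by adding to $g$ an element of size $O(\varepsilon)$ of that subspace.

**Proposition 2.**

1. *$\mathrm K_1(x)>0$ for all $x$.*
2. *The open set $U$ of points near which $\beta$ is constant is dense, and contains $\{\beta=1\}$.*
3. *$\beta(x)=1$ iff $\det$ takes both signs on $W_x$.*
4. *If $d$ is odd, or if the field $F$ is stationary, then $\beta\equiv1$.*

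**Proof.** The singular matrices of $W_x$ are the projection of
$$\{([v],M)\in\mathbb{RP}^{d-1}\times W_x:Mv=0\},$$
an algebraic set of dimension $\dim W_x-1$. So almost every matrix of $W_x$ is invertible, which gives 1.

Take $g$ attaining $\beta(x)$, and a non-zero $v\in\ker dg(x)$. Correcting $g$ at $(x',v)$ shows that $\beta(x')\le\beta(x)$ for $x'$ near $x$. Hence, in any open set, the points where $\beta$ is minimal form an open set. This gives 2.

Suppose $M\in W_x$ has kernel $\mathbb Rv$. Choose $N$ in the direction of $W_x$ with $Nv\notin\operatorname{Im}M$. Then $\det(M+sN)$ changes sign at $s=0$. If instead $\beta(x)\ge2$, the fibres of the projection above have dimension at least $1$. The singular matrices then have codimension at least $2$ in $W_x$, so their complement is connected. This gives 3.

The first dimension count also provides an invertible $N$ in the direction of $W_x$. For odd $d$, the polynomial $\det(M+sN)$ has odd degree and changes sign.

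Finally, let $F$ be stationary and $\chi\in\mathcal C_c^\infty(\mathbb R^d)$. The form $\chi\,dy$ has a bounded primitive. Pulling it back shows that $\chi(F)\det dF$ is the divergence of an integrable stationary vector field, so it has mean zero. Letting $\chi\to\delta_0$ gives $\mathbb E[\det dF(x)\mid F(x)=0]=0$. By 1, both signs occur. ∎

## 5. Second order

Let $\mathcal N_\rho(x)$ be the number of zeros in the ball $B(x,\rho)$. For $x\in U$ and $|v|=1$, let $\mathcal D$ be the coefficient of $s^{\beta(x)}$ in $\det\big(dF(x)+s\,d^2F(x)(v,\cdot)\big)$. Put
$$k(x,v)=4^{-\beta(x)}\,\phi_{(F(x),dF(x)v)}(0)\ \mathbb E\big[\mathcal D^2\mid F(x)=0,\ dF(x)v=0\big].$$

**Theorem 5.1.** *On the dense open set $U$ we have $\beta\in\{1,2\}$. Locally uniformly in $x\in U$, and uniformly in $|v|=1$,*
$$\mathrm K_2\big(x+\tfrac r2v,\,x-\tfrac r2v\big)=r^{2\beta(x)-d}\big(k(x,v)+O(r)\big).\tag{4}$$
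*The function $k$ is continuous and $k(x,\cdot)\not\equiv0$. Consequently, for some $\kappa(x)\in(0,\infty)$,*
$$\mathbb E[\mathcal N_\rho(x)(\mathcal N_\rho(x)-1)]\sim\kappa(x)\,\rho^{\,d+2\beta(x)}\qquad(\rho\to0).\tag{5}$$

Suppose that the zero set is stationary. By (5), $\beta$ is then constant on $U$, and the ratio defining $\mathsf R$ has order $\rho^{2\beta-d}$. With Proposition 2, this leaves the following possibilities.

| | $d=1$ | $d=2$ | $d=3$ | $d=4$ | $d\ge5$ |
|---|---|---|---|---|---|
| $\beta=1$ | $\mathsf R=0$ | $0<\mathsf R<\infty$ | $\mathsf R=\infty$ | $\mathsf R=\infty$ | $\mathsf R=\infty$ |
| $\beta=2$ | impossible | $\mathsf R=0$ | impossible | $0<\mathsf R<\infty$ | $\mathsf R=\infty$ ($d$ even) |

Our main result identifies the fields with $d=\beta=2$.

**Theorem 5.2.** *Let $d\ge2$. Let $F$ be centred, satisfy Assumption 2.1, and have a stationary zero set. Then $\mathsf R=0$ if and only if $d=2$ and*
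$$F(x)=G(x)\,\mathsf f(Lx),$$
*where $\mathsf f$ is a GEF, $L:\mathbb R^2\to\mathbb C$ is a real-linear isomorphism, and $G:\mathbb R^2\to GL_2(\mathbb R)$ is smooth and deterministic.*

**Corollary 5.3.** *Among fields satisfying Assumption 2.1:*

1. *Stationary locally repulsive zero sets exist in $\mathbb R^d$ iff $d\in\{1,2,4\}$.*
2. *Let $\psi$ be a centred Gaussian function on $\mathbb R^d$, $d\ge2$, and $F=\nabla\psi$. The critical points are stationary and strongly repulsive iff $d=2$ and, after a linear change of variable,*
$$\psi(z)=\psi(0)+\operatorname{Re}\int_0^ze^{h}\,\mathsf f$$
*with $h$ deterministic and entire. All critical points are then saddles.*
3. *For $d\ge2$, no stationary determinantal process with a continuous Hermitian kernel is the zero set of a centred Gaussian field. This applies to the Ginibre process.*

**Example 2.** For the GEF, at $x=0$ we have $\mathcal D=|\mathsf f''(0)|^2$ and $\mathbb E\mathcal D^2=8$. Formula (4) gives the known behaviour $\mathrm K_2\sim r^2/(2\pi^2)$.

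**Example 3.** Let $F$ consist of two independent circularly symmetric Gaussian entire functions on $\mathbb C^2$ with covariance $e^{z\cdot\bar w}$. Its zeros are stationary, with intensity $2/\pi^2$. At $x=0$, $\mathcal D$ has the law of $2|\det Z|^2$, where $Z$ is a standard complex Gaussian $2\times2$ matrix. Since $\mathbb E|\det Z|^4=12$, we get $k=3/\pi^4$ and $\mathsf R=3/4$. This is the value found in [BSZ01].

### 5.1. Discussion and related literature

Both exponents were known in particular models. The order $r^{2-d}$ for critical points of stationary isotropic fields is due to Beliaev, Cammarota and Wigman [BCW19, BCW20] in the plane, and to Azaïs and Delmas [AD22] in all dimensions. In the planar case $\mathcal D=\partial_{111}\psi\,\partial_{22}\psi$ is the quantity appearing in [LL22], and we borrow the symmetric conditioning of Section 6.2 from that paper. The order $r^{4-d}$ for the standard holomorphic ensembles is due to Bleher, Shiffman and Zelditch [BSZ01].

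The new content of Theorem 5.1 is that no other exponent occurs, whatever linear relations the derivatives of $F$ satisfy within Assumption 2.1. In $\mathbb R^3$, for instance, the zeros of every such field attract each other at every point.

The closest predecessor of Theorem 5.2 is Sodin's theorem [Sod00], based on Calabi's rigidity. Its polarisation argument is the last step of our proof. Non-analytic relatives of the GEF, whose invariance is built into the covariance, are studied in [FHKR24, HOR25]. The survey [Lac25] discusses the exceptional position of the GEF. Analysing Kac–Rice densities by interpolation is a standard idea, see for example [NS12, GS24].

We do not classify the fields with $\beta=2$ in dimension $d\ge4$, and Theorem 5.2 is proved only for centred fields. The results concern the full zero set. Subsets such as local maxima can repel more strongly [LL22].

## 6. Proofs

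### 6.1. Dependency of derivatives

Fix $x\in U$ and write $\beta=\beta(x)$.

**Lemma 1.** *Let $g\in\mathcal E$ with $g(x)=0$, and suppose that the kernel $\mathcal K$ of $M=dg(x)$ has dimension $\beta$. Define the symmetric bilinear map*
$$q:\mathcal K\times\mathcal K\to\mathbb R^d/\operatorname{Im}M,\qquad q(u,v)=d^2g(x)(u,v)\bmod\operatorname{Im}M.$$
*If $q(u,v)=0$ for some non-zero $u,v$, then $q\equiv0$.*

**Proof.** Choose $a$ with $d^2g(x)(u,v)+Ma=0$. Set $x_s=x+su$ and $v_s=v+sa$. Both $g(x_s)$ and $dg(x_s)v_s$ are $O(s^2)$. Correcting $g$ at $(x_s,v_s)$ produces a singular matrix
$$M_s=M+s\,d^2g(x)(u,\cdot)+O(s^2)\in W_{x_s}.$$
As $\beta(x_s)=\beta$, we have $\operatorname{rank}M_s\le\operatorname{rank}M$. In bases where $M=\operatorname{diag}(\mathrm{Id},0)$, the Schur complement of the upper left block of $M_s$ therefore vanishes. This complement is $s\,q(u,\cdot)+O(s^2)$, so $q(u,\cdot)=0$.

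By symmetry, $q(w,u)=0$ for every non-zero $w\in\mathcal K$. The same argument applied to $(w,u)$ gives $q(w,\cdot)=0$. ∎

**Lemma 2.** *We have $\beta\le2$, and $k(x,v)>0$ for some $v$.*

**Proof.** Choose a unit vector $v$ in the kernel of a matrix attaining $\beta$, and condition on $F(x)=dF(x)v=0$. Some minor of $dF(x)$ of size $d-\beta$ is a non-zero polynomial on the conditional support. Hence $\dim\ker dF(x)=\beta$ a.s.

Apply Assumption 2.1 to the curves $x+sv+s^2a/2$. It shows that the conditional field
$$v^\perp\ni a\longmapsto d^2F(x)(v,v)+dF(x)a\in\mathbb R^d$$
is non-degenerate at each $a$. Its parameter has dimension $d-1$, so it a.s. has no zero, by Bulinskaya's lemma [AW09, Proposition 6.11]. This means that $q(v,v)\ne0$. By Lemma 1, $q(u,w)\neq0$ for all non-zero $u,w\in\mathcal K$. In particular $q(v,\cdot)$ is invertible, so $\mathcal D\ne0$ a.s. and $k(x,v)>0$.

The rest is Hopf's argument [Hop40]. Since $q(u,u)-q(w,w)=q(u-w,u+w)$, the map $[u]\mapsto q(u,u)/|q(u,u)|$ is a continuous injection $\mathbb{RP}^{\beta-1}\to\mathbb S^{\beta-1}$. For $\beta\ge3$, invariance of domain would make it a homeomorphism. This is impossible because the fundamental groups differ. ∎

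### 6.2. Conditioning and proof of Theorem 5.1

Let $y_\pm=x\pm rv/2$, and
$$Y_r=\Big(\frac{F(y_+)+F(y_-)}2,\ \frac{F(y_+)-F(y_-)}r\Big),\qquad Y_0=(F(x),dF(x)v).$$
The errors below hold in every $L^p$, locally uniformly in $(x,v)$. We have $Y_r=Y_0+O(r^2)$. So $Y_r$ is non-degenerate for small $r$, and (1) gives $F^{Y_r}=F^{Y_0}+O(r^2)$ locally in $\mathcal C^1$. With $M=dF^{Y_0}(x)$,
$$dF^{Y_r}(y_\pm)=M\pm\tfrac r2\,d^2F^{Y_0}(x)(v,\cdot)+O(r^2).$$
Since $\dim\ker M\ge\beta$, the polynomial $N\mapsto\det(M+N)$ has no term of degree less than $\beta$. Therefore
$$\det dF^{Y_r}(y_\pm)=(\pm r/2)^\beta\,\mathcal D(F^{Y_0})+O(r^{\beta+1}).$$
The density of $(F(y_+),F(y_-))$ at $0$ is $r^{-d}\phi_{Y_r}(0)$, so Theorem 3.1 gives (4). Continuity of $k$ follows from (1). Integrating (4) gives (5), with
$$\kappa(x)=\iint_{B(0,1)^2}|y-y'|^{2\beta-d}\,k\Big(x,\frac{y-y'}{|y-y'|}\Big)\,dy\,dy'.$$
This is finite, and it is positive by Lemma 2. ∎

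### 6.3. Proof of Theorem 5.2: a first order equation

The fields in the statement have stationary zeros, and their Jacobian determinant has constant sign at the zeros. So $\beta=2$ and $\mathsf R=0$.

Conversely, let $F$ be centred with stationary zeros and $\mathsf R=0$. By Theorem 5.1 and Proposition 2, $d=2$ and $\beta\equiv2$.

**Lemma 3.** *After a linear change of variable and a gauge change, $F:\mathbb C\to\mathbb C$ a.s. satisfies*
$$\bar\partial F=b\bar F\tag{6}$$
*for a smooth deterministic function $b$.*

**Proof.** The only singular matrix of $W_x$ is $0$. Hence $W_x$ is a vector space and $M\mapsto Me_1$ is a bijection onto $\mathbb R^2$. Its inverse is
$$y\mapsto\mathbb E[dF(x)\mid F(x)=0,\ dF(x)e_1=y],$$
which is smooth in $x$. After a gauge change we may thus assume $\mathrm{Id}\in W_x$. Then $\det>0$ on $W_x\setminus\{0\}$. It follows that $W_x=\operatorname{span}(\mathrm{Id},\mathsf j_x)$ for a unique positively oriented $\mathsf j_x$ with $\mathsf j_x^2=-\mathrm{Id}$.

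Identify $(\mathbb R^2,\mathsf j_x)$ with $\mathbb C$, and let $|\cdot|_x$ be the resulting modulus. Given $F(x)=0$, we have $dF(x)v=\zeta v$ for a non-degenerate Gaussian $\zeta\in\mathbb C$. So the conditioning in $k(x,v)$ does not depend on $v$, and the density factor is proportional to $|v|_x^{-2}$.

Let $g\in\mathcal E$ satisfy $g(x)=0$ and $dg(x)=0$. A correction of size $O(s^2)$ makes $g$ vanish at $x+su$, so that $s\,d^2g(x)(u,\cdot)+O(s^2)\in W_{x+su}$. Hence $d^2g(x)(u,\cdot)\in W_x$. By symmetry, $d^2g(x)(u,v)=\alpha uv$ for some $\alpha\in\mathbb C$, and $\mathcal D=|\alpha|^2|v|_x^2$. We obtain
$$k(x,v)=k_0(x)|v|_x^2,\qquad k_0(x)>0.$$
By stationarity and (4), $k$ does not depend on $x$. Therefore $\mathsf j_x$ is constant.

After a linear change in the source and target, $\mathsf j_x$ is multiplication by $i$. Then $\bar\partial F(z)$ vanishes given $F(z)=0$, so regression gives $\bar\partial F=aF+b\bar F$ with smooth deterministic coefficients. Solve $\bar\partial u=a$ on $\mathbb C$ and replace $F$ by $e^{-u}F$. ∎

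### 6.4. The three-point function

At a point $z$, write $c_n=\partial^nF(z)/n!$ and $\xi=(c_0,c_1,c_2)$. By (6), every Taylor coefficient of degree $n$ other than $c_n$ is a real-linear function of $c_0,\dots,c_{n-1}$. Hence $(\xi,c_3)$ is non-degenerate by Assumption 2.1, and $\xi=0$ means that $z$ is a zero of multiplicity at least $3$.

Let $\mathbb P_z$ be the law of $F$ given $\xi=0$, weighted by $|c_3|^6$ and normalised. Put
$$C_3(z)=\phi_\xi(0)\,\mathbb E[|c_3|^6\mid\xi=0]>0,\qquad A(z)=\mathbb E_z[c_4/c_3].$$
The next lemma uses only (6) and Assumption 2.1.

**Lemma 4.** *Let $w_1,w_2,w_3$ be distinct real numbers and $\mathsf V=\prod_{i<j}(w_i-w_j)$. As $t\to0$ in $\mathbb C$,*
$$\frac{\mathrm K_3(z+tw_1,z+tw_2,z+tw_3)}{C_3(z)\,\mathsf V^2|t|^6}=1+\sum_{1\le j+k\le3}\kappa_{jk}\,t^j\bar t^{\,k}+O(|t|^4),$$
*where the sum is finite and $j,k\in\mathbb Z$. There is $A_*(z)\in\mathbb C$, independent of the $w_i$, such that:*

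1. $\kappa_{10}=(w_1+w_2+w_3)(4A+A_*)$.
2. *For $(w_i)=(1,2,-3)$, $\ \kappa_{11}=-\frac{28}3|b(z)|^2$.*
3. *For $(w_i)=(1,2,-3)$, if $db(z)=0$, then $\kappa_{21}=\frac94|b(z)|^2(2A+A_*)$.*

**Proof.** Take $z=0$.

*Step 1: rescaling.* The function $F_t(w)=t^{-3}F(tw)$ solves (6) with coefficient $\tau b(tw)$, where $\tau=\bar t^4/t^3$. Let $p(w)=\prod(w-w_i)$.

Let $Ig\in\mathcal P_2=\operatorname{span}_{\mathbb C}(1,w,w^2)$ be the interpolant of $g$ at the $w_i$, and let $J=1-I$. The coefficient of $w^2$ in $Ig$ is
$$[g]=\sum_i g(w_i)/p'(w_i).$$
Define $T(w^j\bar w^k)=w^j\bar w^{k+1}/(k+1)$. On polynomials in $(w,\bar w)$ of degree at most $6$, let
$$Sg=T\big(\tau b(tw)\,\bar g\big),$$
where $b$ is replaced by its Taylor series and the result is truncated at degree $6$. The operator $S$ is antilinear, with norm $O(|t|)$.

Put $\Phi_t=\sum_{n\le6}c_nt^{n-3}w^n$. Taylor's formula and (6) give
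$$F_t=(1-S)^{-1}\Phi_t+O(|t|^4).$$
The error is linear in $F$, and is bounded locally in $\mathcal C^1$ by $C|t|^4\|F\|_{\mathcal C^7(D_1)}$.

*Step 2: the conditioning.* With $e=\sum w_i$, division by $p$ gives
$$P:=J\Phi_t=p(w)\big(c_3+tc_4(w+e)+O(t^2)\big),$$
where $P$ is a polynomial in $w$ and $t$ involving only $c_3,\dots,c_6$. Let $\hat F=(1-JS)^{-1}P$. Then $I\hat F=0$ and $(1-S)\hat F=P-IS\hat F$, so
$$F_t=\hat F+(1-S)^{-1}(I\Phi_t+IS\hat F)+O(|t|^4).$$
Let $\Lambda$ be the restriction of $I(1-S)^{-1}$ to $\mathcal P_2$. Define $\eta=(\eta_0,\eta_1,\eta_2)$, a linear functional of $F$, by $\Lambda^{-1}IF_t=\sum_{j\le2}(c_j-\eta_j)t^{j-3}w^j$. Then
$$\sum_{j\le2}\eta_jt^{j-3}w^j=-I\Big(\sum_{n=3}^6c_nt^{n-3}w^n\Big)-IS\hat F+O(|t|^4).\tag{7}$$
The three points are zeros iff $\xi=\eta$, and in that case $F_t=\hat F+O(|t|^4)$.

The linear map $\xi-\eta\mapsto(F(tw_i))_i$ has real determinant $\mathsf V^2|t|^6\det\Lambda$. At a zero, $\det dF=|\partial F|^2$. Theorem 3.1 therefore gives
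$$\frac{\mathrm K_3}{\mathsf V^2|t|^6}=\frac{\phi_{\xi-\eta}(0)\,\mathbb E[X\mid\xi=\eta]}{\det\Lambda}+O(|t|^4),\qquad X=\prod_i\Big|\frac{\partial\hat F(w_i)}{p'(w_i)}\Big|^2.\tag{8}$$
Gaussian densities and conditional moments are smooth functions of the covariances as long as the conditioning vector is non-degenerate. So (8) has an expansion in monomials in $t,\bar t,\tau,\bar\tau$.

We have $\tau\bar\tau=|t|^2$, and $\tau$ has angular frequency $-7$. A monomial of degree at most $3$ with unequal powers of $\tau$ and $\bar\tau$ thus has frequency at least $5$ in absolute value. The only relevant monomials are:

- $t$, for $\kappa_{10}$;
- $t\bar t$ and $\tau\bar\tau$, for $\kappa_{11}$;
- $t^2\bar t$ and $t\tau\bar\tau$, for $\kappa_{21}$.

By the same smoothness,
$$\phi_{\xi-\eta}(0)\,\mathbb E[|c_3|^6\mid\xi=\eta]=C_3\big(1+\Psi(\eta)\big)+O(\mathbb E|\eta|^2)$$
with $\Psi$ real-linear. Define $A_*$ by $\Psi(0,0,-\zeta c_3)=2\operatorname{Re}(A_*\zeta)$ for $\zeta\in\mathbb C$.

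*Step 3: terms without $\tau,\bar\tau$.* These are obtained by setting $S=0$. To first order,
$$X=|c_3|^6\big(1+2\operatorname{Re}(4et\,c_4/c_3)\big),\qquad\eta=(0,0,-etc_3).$$
This proves 1. Here and below, division by $c_3$ is harmless because $X$ is a polynomial in the $c_n,\bar c_n$.

From now on $(w_i)=(1,2,-3)$, so $e=0$ and $p=w^3-7w+6$. For $S=0$, both $\eta$ and $\prod_i(P'(w_i)/p'(w_i))-c_3^3$ are, up to $O(|t|^4)$, polynomials in $t$ divisible by $t^2$. Hence $t\bar t$ and $t^2\bar t$ do not appear.

*Step 4: terms with $\tau\bar\tau$.* To compute the coefficient of $\tau\bar\tau$, we may replace $S$ by $\tau b(0)S_0$, where $S_0g=T\bar g$. The same holds for $t\tau\bar\tau$ if $db(0)=0$. The truncation only affects terms of order $|t|^4$. Write $\varepsilon=|\tau b(0)|^2$. Since the nodes are real, $\bar w$ can be replaced by $w$ under $I$, and
$$Iw^3=7w-6,\qquad Iw^4=7w^2-6w,\qquad[w^5]=-6.$$

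*The determinant.* We have $IS_0w^j=Iw^{j+1}/(j+1)$ and $IS_0^2w^j=Iw^{j+2}/(j+1)$. The complex traces of $IS_0^2$ and $(IS_0)^2$ on $\mathcal P_2$ are therefore $35/6$ and $7/3$. Antilinear maps have zero real trace, so
$$\log\det\Lambda=\Big(2\cdot\frac{35}6-\frac73\Big)\varepsilon+O(|t|^4)=\frac{28}3\varepsilon+O(|t|^4).\tag{9}$$

*The shift $\eta$.* Let $Q=\int_0^wp=\frac14w^4-\frac72w^2+6w$. Then $IQ=-\frac74w^2+\frac92w$, and
$$[S_0JS_0p]=[wQ]-\Big[\int_0^wIQ\Big]=\frac92-\frac94=\frac94.$$
By (7), $\eta=O(|t|^2)$. Its only relevant term is $(0,0,-\frac94\varepsilon tc_3)$, which contributes $2\operatorname{Re}(\frac94\varepsilon tA_*)$ to $\Psi(\eta)$.

*The weight $X$.* Write $\partial\hat F(w_i)=P'(w_i)(1+x_i+y_i+\cdots)$, where $x_i$ comes from $JSP$ and $y_i$ from $JSJSP$. The terms of $X$ with exactly one $\tau$ and one $\bar\tau$ are
$$\prod_i|P'(w_i)/p'(w_i)|^2\ \Big(\big|\textstyle\sum x_i\big|^2+2\operatorname{Re}\sum y_i\Big).$$
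Let $s=tc_4/c_3$. For any polynomial $g$ we have $[\partial Ig]=0$ and $[w\,\partial Ig]=2[g]$. Hence
$$c_3\sum_i\frac{\partial(Jg)(w_i)}{P'(w_i)}=[\partial g]-s[w\,\partial g]+2s[g]+O(|t|^2\|g\|).$$
The polynomial $SP$ is antiholomorphic, so $\sum x_i=O(|t|^2)$. In particular $X=|c_3|^6+O(|t|^2)$.

Next, $SJSP$ is $\varepsilon\bar w\int_0^wP$ plus an antiholomorphic polynomial. Its $\partial$-derivative $\varepsilon\bar wP$ vanishes at the nodes. Hence
$$\sum y_i=2s\cdot\tfrac94\varepsilon+O(|t|^4).$$
After taking expectations and dividing by $C_3$, the weight contributes $2\operatorname{Re}(\frac94\varepsilon t\cdot2A)$.

The perturbations of the determinant, the shift and the weight are each $O(|t|^2)$. Their contributions to (8) therefore add, up to $O(|t|^4)$. Together with (9), this proves 2 and 3. ∎

**Lemma 5.** *If the zeros are stationary, then $|b|$ is a constant $m$. If $m>0$ and $b=me^{i\theta}$ with $\theta$ smooth and real, then $A-i\partial\theta$ is constant.*

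**Proof.** By stationarity, the $\kappa_{jk}$ do not depend on $z$. They are also unchanged when each $w_i$ is replaced by $w_i+1$. So $|b|$ is constant and $A_*=-4A$.

For holomorphic $h$, the field $e^{-h}F$ solves (6) with coefficient $be^{-2i\operatorname{Im}h}$. This change replaces $i\partial\theta$ by $i\partial\theta-h'$ and $A$ by $A-h'$. It does not change the zeros.

Given $z$, take $h(w)=i\partial\theta(z)(w-z)$. The new coefficient has zero differential at $z$. Lemma 4 and the identity $A_*=-4A$, both applied to the new field, give
$$\kappa_{21}=-\tfrac92m^2\big(A(z)-i\partial\theta(z)\big).\qquad∎$$

### 6.5. The coefficient $b$ vanishes

Assume for contradiction that $m>0$. In this subsection, the positive constants $c,C$ do not depend on $z$.

Let $\lambda>0$ be the intensity of the zeros and $\ell(z)=\mathbb E\log|F(z)|$. By (2) and (3),
$$\Delta\ell=2\pi\lambda+4\operatorname{Re}\partial\omega,\qquad\omega=\mathbb E[b\bar F/F],\quad|\omega|\le m.\tag{10}$$
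Subtract from $\ell(w)$ the function $\pi\lambda|w-z|^2/2$ and the real part of the Cauchy transform of $\omega\mathbf 1_{D(z,5)}$. What remains is harmonic on $D(z,5)$. So there is a holomorphic $h_z$ with
$$|\ell-\operatorname{Re}h_z|\le C\quad\text{on }D(z,5).\tag{11}$$
The field $F_z(w)=(e^{-h_z}F)(z+w)$ solves (6) on $D_5$, with coefficient
$$b_z(w)=m\,e^{i(\theta-2\operatorname{Im}h_z)(z+w)}.$$
By (2), $c\le\|F_z(w)\|_2\le C$ on $D_5$.

Let $F_z=F_z^\circ+R\xi$ be the regression (1) on the coefficients $\xi=(c_0,c_1,c_2)$ of $F_z$ at $0$. Since $F$ is centred, $\|F_z^\circ(w)\|_2\le C$. The sub-mean value inequality gives
$$\mathbb E\sup_{D_4}|F_z|^2+\mathbb E\sup_{D_4}|F_z^\circ|^2\le C.\tag{12}$$

**Lemma 6.** *We have $\|c_3(F_z^\circ)\|_2\ge c$.*

**Proof.** *Step 1: the other zeros under $\mathbb P_z$.* Apply Theorem 3.1 at the triple $(z+tw_i)_i$, with $\varphi$ a bounded continuous function of the zero counting measure recentred at $z$. The resulting density is continuous in the triple, by Section 2.2. By stationarity it does not depend on $z$.

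Divide by $\mathrm K_3$ and let $t\to0$. In (8), the conditional field converges to $F^\xi$, and the weight converges to $|c_3|^6$ in every $L^p$. Hence $\mathbb E_z\varphi$ does not depend on $z$. We can thus fix $r\in(0,1)$ such that, for all $z$,
$$\mathbb P_z\big(z\text{ is the only zero in }D(z,4r)\big)\ge3/4.\tag{13}$$

*Step 2: the conditional field is not small.* We claim that $\sigma^2:=\mathbb E\sup_{D_{2r}}|F_z^\circ|^2\ge c$.

By Lemma 4, there are three disjoint discs in $D_r$ on whose product $\mathrm K_3$ is bounded and positive. Consider the event that:

- $F_z$ has a zero in each of these discs;
- its zeros in $D_4$ are simple and $\delta$-separated;
- $\sup_{D_4}|F_z|\le M$ and $|F_z(0)|\ge1/M$.

By stationarity, (2) and (12), we can choose $\delta,M,p_0>0$, independent of $z$, so that this event has probability at least $2p_0$.

A solution $g$ with these properties has at most $C$ zeros in $D_4$, and
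$$|g(w)|\ge c\min\big(1,\operatorname{dist}(w,\,g^{-1}(0)\cap D_4)\big),\qquad w\in D_r.\tag{14}$$
Indeed, by Proposition 1 and Hurwitz's theorem, its holomorphic factor ranges over a compact family of non-zero functions with simple zeros.

Put $\epsilon=\sigma/\sqrt{p_0}$, and suppose that $\epsilon\le1/(2M)$, since otherwise the claim holds. With probability at least $p_0$, the event above occurs and $\sup_{D_{2r}}|F_z^\circ|\le\epsilon$.

The function $R\xi$ lies in a fixed real vector space of dimension $6$. The unit sphere of this space, for the supremum norm on $D_{2r}$, is covered by $C\epsilon^{-5}$ balls of radius $\epsilon$. The realisations just described therefore fall into at most $C\epsilon^{-5}$ classes. Two members $g_1,g_2$ of one class satisfy $|g_1-\alpha g_2|\le C\epsilon$ on $D_{2r}$, for some $\alpha\in[1/C,C]$.

By (14), the zeros in $D_r$ of any member of a class are within $C\epsilon$ of the zeros of a fixed representative. So, with probability at least $p_0$, a triple of zeros lies in a deterministic subset of the product of the three discs, of volume at most $C\epsilon^{-5}\epsilon^6$. The recentred zero set has the same law for all $z$, and $\mathrm K_3$ is bounded on that product. Hence $p_0\le C\epsilon$, proving the claim.

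*Step 3: conclusion.* By Step 2 and the sub-mean value inequality, $\|F_z^\circ(w_0)\|_2\ge c$ for some $w_0\in D_{3r}$. The density of $\mathbb P_z$ with respect to the unweighted conditional law is $|c_3|^6/\mathbb E|c_3|^6$. Its $L^2$ norm is bounded by a universal constant.

Using (2), (12) and (13), with $\mathbb P_z$-probability at least $1/2$ the field $F_z^\circ$ is bounded by $C$ on $D_4$, has modulus at least $c$ at $w_0$, and vanishes in $D_{4r}$ only at $0$. On this event, Proposition 1 gives $F_z^\circ=w^3\Phi e^s$, where $\Phi$ is zero-free and bounded by a constant $C'$ on $D_{4r}$. Harnack's inequality for $\log(C'/|\Phi|)$ yields $|c_3|\ge c$.

By Cauchy–Schwarz, this inequality also has probability bounded below under the unweighted conditional law. ∎

**Lemma 7.** *We have*
$$|A(z)-h_z'(z)|\le C(1+\Theta_z),\qquad\Theta_z=\int_{D_1}\frac{|b_z(w)-b_z(0)|}{|w|^2}\,d^2w.$$

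**Proof.** Write $F_z^\circ=w^3g$. Proposition 1 gives $\|g\|_{\mathcal C^{1/2}(D_1)}\le C\sup_{D_4}|F_z^\circ|$. By Stokes' formula and Taylor's formula at $0$,
$$c_4(F_z^\circ)=\frac1{2\pi i}\oint_{|w|=1}\frac{F_z^\circ}{w^5}\,dw-\lim_{\epsilon\to0}\frac1\pi\int_{\epsilon<|w|<1}b_z\bar g\,\frac{\bar w^3}{w^5}\,d^2w.$$
The kernel $\bar w^3/w^5$ has zero mean on circles, so we may subtract $b_z(0)\overline{g(0)}$ from $b_z\bar g$. This gives $|c_4|\le C(1+\Theta_z)\sup_{D_4}|F_z^\circ|$. With $c_3,c_4$ the coefficients of $F_z^\circ$,
$$|A(z)-h_z'(z)|\le\frac{\mathbb E[|c_3|^5|c_4|]}{\mathbb E|c_3|^6}\le C\,\frac{\|c_4\|_2}{\|c_3\|_2}.$$
Conclude by (12) and Lemma 6. ∎

Let $\chi$ be a smooth radial probability density supported in $D_1$. Consider the smooth function
$$V=i\partial\theta-2\partial(\ell*\chi).$$
By (11), $|V-(i\partial\theta-h_z')|\le C$ on $D(z,1)$. In particular $|\nabla b_z(w)|\le C(1+|V(z+w)|)$ on $D_1$. Lemmas 5 and 7 now give, for all $z$ and all $\epsilon\in(0,1]$,
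$$|V(z)|\le C(1+\Theta_z)\le C\Big(1+\log\frac1\epsilon+\epsilon\sup_{D(z,\epsilon)}|V|\Big).$$

Take $\epsilon=1/|V(z)|$. If $|V(z)|$ exceeds a fixed constant, this inequality provides a point $z'$ with $|z'-z|\le1/|V(z)|$ and $|V(z')|\ge2|V(z)|$. Iterating would give a convergent sequence along which $|V|\to\infty$, contradicting continuity. So $V$ is bounded.

On the other hand, $\theta$ is real, so (10) gives
$$\operatorname{Re}\bar\partial V+2\operatorname{Re}\partial(\omega*\chi)=-\pi\lambda.$$
The left side is the divergence of a bounded vector field, so its integral over $D_\rho$ is $O(\rho)$ as $\rho\to\infty$. The integral of the right side is $-\pi^2\lambda\rho^2$. This contradiction proves that $b\equiv0$.

### 6.6. End of the proof of Theorem 5.2

Now $F$ is entire, but it is not yet known to be circularly symmetric. By (10), after a dilation and a holomorphic gauge change, $\ell(z)=|z|^2/2$. The field $Y=\log|F|-|z|^2/2$ has bounded second moments by (2), and $\Delta Y=2\pi\mathcal N_F-2$.

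Let $\varphi\in\mathcal C_c^\infty$ have integral zero, and let $\chi_n=n^{-2}\chi(\cdot/n)$. By the mean value property, the logarithmic potential $u_n$ of $\varphi-\varphi*\chi_n$ has compact support. Since $\|\varphi*\chi_n\|_{L^1}\to0$,
$$\int Y\varphi=\lim_{n\to\infty}\int u_n\,(2\pi\,d\mathcal N_F-2\,d^2z)\quad\text{in }L^2.$$
Hence $Y$ is stationary modulo additive constants.

Put $F^a(z)=F(z+a)e^{-\bar az-|a|^2/2}$, so that $Y(z+a)=\log|F^a(z)|-|z|^2/2$. The modulus of an entire function determines it up to a constant phase. Therefore the law of $F^a(z)/F^a(w)$ does not depend on $a$.

**Lemma 8.** *Let $X,X'$ be non-degenerate centred Gaussian vectors in $\mathbb C^2=\mathbb R^4$. If $X_1/X_2$ and $X_1'/X_2'$ have the same law, then $X'$ has the law of $\zeta X$ for some $\zeta\in\mathbb C\setminus\{0\}$.*

**Proof.** The density of $X$ is proportional to $e^{-H-\operatorname{Re}B}$, where $H$ is a positive definite Hermitian form and $B$ is a complex quadratic form. Integrating in polar coordinates along complex lines, the density of $X_1/X_2$ at $u$ is proportional to
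$$\int_0^{2\pi}\frac{d\vartheta}{(H+|B|\cos\vartheta)^2}=\frac{2\pi H}{(H^2-|B|^2)^{3/2}},$$
with $H,B$ evaluated at $(u,1)$. So the rational function $H^2/(H^2-|B|^2)^3$ of $(u,\bar u)$ is known up to a constant.

The polynomial $H$ is irreducible, and it divides $B\bar B$ only if $B=0$. If $B=0$, the rational function is $H^{-4}$. Otherwise it is already in lowest terms. These two cases are distinguished by the numerator.

After scaling $X'$, we thus have $H'=H$ and $H^2-|B'|^2=\alpha(H^2-|B|^2)$ for some constant $\alpha$. As Hermitian forms in $(1,u,u^2)$, $H^2$ has rank $3$, whereas $|B'|^2-\alpha|B|^2$ has rank at most $2$. So $\alpha=1$ and $|B'|=|B|$. Then $B'$ is a unimodular multiple of $B$, which proves the lemma. ∎

Fix distinct points $z,w$ so close that $(F(z),F(w))$ is non-degenerate. For small $a$, Lemma 8 shows that $(F^a(z),F^a(w))$ has the law of $\zeta_a(F(z),F(w))$. We have $|\zeta_a|=1$ because $\mathbb E\log|F^a(z)|=|z|^2/2$. Hence the entire function $\Pi(z,w)=\mathbb E[F(z)F(w)]$ satisfies
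$$|\Pi(z+a,w+a)|=|\Pi(z,w)|\,e^{|a|^2+\operatorname{Re}(\bar a(z+w))}.$$
If $\Pi(z,w)\ne0$, the logarithm of the left side is harmonic near $a=0$, and that of the right side is not. So $\Pi$ vanishes on an open set, hence everywhere. Thus $F$ is circularly symmetric.

It follows that $\ell(z)-\frac12\log\mathbb E|F(z)|^2$ is constant, that is, $\mathbb E|F(z)|^2=Ce^{|z|^2}$. A function holomorphic in $(z,\bar w)$ is determined by its values on the diagonal, so $\mathbb E[F(z)\overline{F(w)}]=Ce^{z\bar w}$. Therefore $F/\sqrt C$ is a GEF. Undoing the changes of variable and gauge proves Theorem 5.2. ∎

### 6.7. Proof of Corollary 5.3

*Part 1.* Necessity is read from the table. For existence, use any smooth stationary process with a positive spectral density when $d=1$, and Examples 2 and 3 when $d=2,4$.

*Part 2.* Sufficiency is clear. For necessity, Theorem 5.2 gives, after a linear change of variable, $\partial\psi=g_1\mathsf f+g_2\bar{\mathsf f}$ with $g_1,g_2$ smooth and deterministic. The quantity
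$$\bar\partial\partial\psi=(\bar\partial g_1)\mathsf f+(\bar\partial g_2)\bar{\mathsf f}+g_2\overline{\mathsf f'}$$
is real, and $(\mathsf f(z),\mathsf f'(z))$ is non-degenerate. Hence $g_2\equiv0$, and then $\bar\partial g_1\equiv0$. As the gauge is invertible, $2g_1=e^h$ with $h$ entire. Integrating gives the formula. Non-degenerate critical points of a harmonic function are saddles.

*Part 3.* A stationary determinantal process with a continuous Hermitian kernel has $\mathsf R=0$ and $\mathrm K_2\le\mathrm K_1^2$. By Theorem 5.2, it would be a linear image of the zeros of the GEF. For these, Hannay's formula [Han96] at distance $r$, with $s=r^2/2$, reads
$$\frac{\mathrm K_2}{\mathrm K_1^2}=\coth s+\frac{s(s\cosh s-2\sinh s)}{\sinh^3s}.$$
This exceeds $1$ for $s\ge2$, a contradiction. ∎
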